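\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{known}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ddbar}{\partial\overline\partial}
\newcommand{\av}{\operatorname{av}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Strictly psh functions near hypersurfaces in $\P^2$]{Strictly plurisubharmonic functions near real hypersurfaces in the projective plane}
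\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every compact real hypersurface of class $\Cc^{1,1}$ in $\P^2$ has a neighborhood carrying a strictly psh function. So does the closure of every pseudoconvex domain with $\Cc^{1,1}$ boundary. This answers a question of Sibony in dimension two, without his topological hypothesis.

It follows that on every smooth pseudoconvex domain $U\subset\P^2$ the $\dbar$-equation can be solved in all Sobolev spaces $W^s$, $s\in\mathbb N$, and in $\Cc^\infty(\overline U)$. Moreover, $\overline U$ embeds in some $\C^N$, and $\dbar$ has closed range in $L^2$ on $\P^2\setminus\overline U$.
\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020:} Primary: 32U10, 32W05, 32U40; Secondary: 32V40, 37F75

\section{Introduction}

This paper concerns plurisubharmonic (psh) functions near a real hypersurface $Z$ of $\P^2$, and the Cauchy--Riemann equations on its two sides. By duality, either there is a strictly psh function near a compact $Z$, or $Z$ supports a non-zero positive $\ddbar$-closed current. We show that the second case never occurs.

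Much of the interest of this alternative comes from the following result. Here $W^s$ is the $L^2$ Sobolev space.

\begin{known}[Kohn \cite{Ko1,Ko2}]
Let $U$ be a relatively compact pseudoconvex domain with $\Cc^\infty$ boundary in a complex manifold. Assume there is a smooth strictly psh function near $\overline U$. Let $q\geq1$ and $s\in\mathbb N$. Then every $\dbar$-closed $f\in W^s_{p,q}(U)$ can be written $f=\dbar u$ with $\|u\|_{W^s}\leq C_s\|f\|_{W^s}$. If $f$ is smooth on $\overline U$, there is a solution smooth on $\overline U$.
\end{known}

In $\C^n$ the hypothesis on the psh function is automatic. A pseudoconvex domain $U\subsetneq\P^n$ is Stein by Takeuchi's theorem \cite{Ta}, but this only gives functions in the interior of $U$.

Our main result is the following. Hypersurfaces are embedded, but need not be closed. The class $\Cc^{1,1}$ (Lipschitz first derivatives) contains the class $\Cc^2$.

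\begin{theorem}\label{T:main}
Let $Z$ be a real hypersurface of class $\Cc^{1,1}$ in $\P^2$, and let $K\subset Z$ be compact. Then there is a smooth strictly psh function in a neighborhood of $K$. Equivalently, no non-zero positive $\ddbar$-closed $(1,1)$-current has compact support in $Z$.
\end{theorem}

Nothing is assumed about the Levi form of $Z$ or about its topology. For a pseudoconvex boundary we get more.

\begin{theorem}\label{T:closure}
Let $U\subsetneq\P^2$ be a pseudoconvex domain with $\Cc^{1,1}$ boundary. Then there is a smooth strictly psh function in a neighborhood of $\overline U$.
\end{theorem}

\begin{corollary}\label{C:dbar}
Let $U\subsetneq\P^2$ be a pseudoconvex domain with $\Cc^\infty$ boundary.
\begin{itemize}
\item[(i)] For $q\geq 1$, the $\dbar$-equation for $(p,q)$-forms can be solved with estimates in $W^s(U)$ for every $s\in\mathbb N$, and it can be solved in $\Cc^\infty(\overline U)$.
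\item[(ii)] On $\P^2\setminus\overline U$, the maximal $L^2$ operator $\dbar$ has closed range in every bidegree.
\item[(iii)] There is a smooth embedding $\overline U\to\C^N$ which is holomorphic on $U$. In particular, bounded holomorphic functions separate the points of $U$.
\end{itemize}
\end{corollary}

The closest earlier result, and the starting point of this work, is the following.

\begin{known}[Sibony \cite{Si}]
Let $U\subset\P^n$ be a domain. There is a strictly psh function near $\partial U$ in each of these cases:
\begin{itemize}
\item[(a)] $n\geq3$, $U$ is pseudoconvex with $\Cc^1$ boundary, and $H^{2n-2}_{\rm dR}(U)\neq0$;
\item[(b)] $n=2$, and $\partial U$ is smooth, connected, real analytic and has a strictly pseudoconvex point.
\end{itemize}
\end{known}

In \cite[Section 6]{Si}, Sibony asks whether the same is true for all smooth pseudoconvex $U\subset\P^n$, $n\geq2$, with $H^2_{\rm dR}(U)=0$. Theorem \ref{T:main} gives a positive answer for $n=2$. We do not treat his question for $n\geq3$. Sobolev estimates on smooth pseudoconvex domains of $\P^n$ were known for small $s<1/2$, see Cao--Shaw--Wang \cite{CSW} and Harrington \cite{Ha}. Estimates of higher order, and the $L^2$ theory on the pseudoconcave side, are the subject of Problems 1 and 2 in Shaw's survey \cite{Sh}.

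A compact Levi-flat hypersurface has no strictly psh function in its neighborhood. Such hypersurfaces were excluded in $\P^n$, $n\geq3$, by Lins Neto \cite{LN}, Siu \cite{Siu} and Cao--Shaw \cite{CS}. For $n=2$ see the partial results in \cite{AB} and the survey \cite{Sha}. Theorem \ref{T:main} covers this case too, but it is only the extreme case of our problem. In general the obstruction to be excluded is a transversally Cantor set, in a hypersurface which may be strictly pseudoconvex everywhere else, and no foliation is given near it.

The proof has three parts. In Section 2 we show that the support $X$ of a positive $\ddbar$-closed current in $Z$ is laminated by complex curves. In Section 3 we prove that this lamination, which has only finite transverse regularity, is part of an algebraic foliation. The reason is that its transverse Taylor coefficients of order $m\geq2$ take values in negative line bundles. For $m=2$ that bundle is the canonical bundle of $\P^2$, which explains the class $\Cc^{1,1}$. In Section 4 we solve a vortex equation on the complement of $X$ and deduce that the normal bundle of the foliation has non-positive self-intersection. This is impossible in $\P^2$. Sections 5 and 6 draw the conclusions.

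\section{Local maximum sets in a real hypersurface}

A non-empty compact set $X\subset\P^2$ is a {\it local maximum set} if there is no point $a\in X$ with a smooth strictly psh function $u$ near $a$ such that $u\leq u(a)$ on $X$ near $a$. The next fact is contained in \cite[Section 3]{Si}.

\begin{proposition}\label{P:HB}
If there is no smooth strictly psh function near a compact set $K$, then $K$ contains a local maximum set.
\end{proposition}

\proof
By the Hahn--Banach theorem, the hypothesis is equivalent to the existence of a non-zero positive $\ddbar$-closed $(1,1)$-current $T$ with support $X\subset K$, see \cite[Proposition 3.1]{Si}. Suppose that $u$ and $a$ are as in the definition, with $u(a)=0$. After subtracting a small multiple of $|z-a|^2$, we have $u<-2c<0$ on $X\cap\partial B$ for a small ball $B$ around $a$. Let $\chi$ be smooth and convex, zero on $(-\infty,-c]$, with $\chi'(0)>0$. Then $\chi(u)$, extended by zero outside $B$, is smooth and psh near $X$, and strictly psh near $a$. So $\langle T,i\ddbar\chi(u)\rangle>0$, a contradiction.
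\endproof

We call a non-empty compact set $X\subset Z$ a {\it lamination} if each of its points has a neighborhood, called a box, in which $X$ is a disjoint union of holomorphic graphs
$$y=y_s(x),\qquad x\in Q,\quad s\in S.$$
Here $(x,y)$ are affine coordinates, $Q\subset\C$ is a square, $S$ is a closed subset of a real interval, and $(x,s)\mapsto(x,y_s(x))$ is a homeomorphism onto its image. The graphs are the {\it plaques}, and they fit together into {\it leaves}.

The following statement is related to the theorems of Tr\'epreau \cite{Tr} and J\"oricke \cite{Jo} on CR orbits. We give a direct proof.

\begin{proposition}\label{P:lam}
A local maximum set $X$ contained in a $\Cc^{1,1}$ hypersurface $Z$ is a lamination.
\end{proposition}

\proof
Locally $Z=\{\rho=0\}$, where $\rho=\Im y-f(x,\Re y)$. Take $x=x_1+ix_2$ and $s=\Re y$ as coordinates on $Z$. The complex tangent line $H$ has an equation $dy=\lambda\,dx$ with $\lambda$ Lipschitz. It is spanned by the Lipschitz fields
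$$V_1=\partial_{x_1}+(\Re\lambda)\partial_s,\qquad V_2=\partial_{x_2}-(\Im\lambda)\partial_s.$$

Let $\psi(x,s)$ be a smooth function whose restriction to $X$ has a local maximum at $b$. We claim that $d\psi$ vanishes on $H_b$. Otherwise $\partial\psi(b)$ and $\partial\rho(b)$ are independent. We then have affine coordinates $z=(z_1,z_2)$ centered at $b$ such that
$$\Re z_1\leq C|z|^2,\qquad|\Re z_2|\leq C|z|^2\qquad\text{on }X\text{ near }b.$$
For $L>2C+1$, consider the strictly psh function
$$u=\Re z_1+L\Re(z_1^2+z_2^2)+|z|^2=\Re z_1+2L(\Re z_1)^2+2L(\Re z_2)^2-(L-1)|z|^2.$$
On $X$ near $b$ we have $u\leq(2C+1-L+o(1))|z|^2\leq0$. This contradiction proves the claim.

Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo} says that a closed set is invariant under the flow of a Lipschitz field which is orthogonal to all its exterior normals, these being defined by touching balls. By the claim, $X$ is invariant under the local flows of $V_1$ and $V_2$. The map
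$$\Gamma(x,s)=e^{x_2V_2}e^{x_1V_1}(0,s)$$
is a homeomorphism from a product $Q\times I$ onto an open subset of $Z$. By invariance, $\Gamma^{-1}(X)=Q\times S$ with $S$ closed in $I$.

Let $Z'=\Gamma(Q\times\operatorname{int}S)$. It is open in $Z$, possibly empty, and contained in $X$. Let $b\in Z'$ be a point where $d\rho$ is differentiable. Suppose that the Levi form at $b$ is not zero. For a suitable sign and a large $L$ we then have
$$\pm\rho+L\rho^2=\Re P(z)+\mathcal L(z)+o(|z|^2),$$
where $P$ is a holomorphic polynomial vanishing at $b$ and $\mathcal L$ is a positive definite Hermitian form. So $\Re P+\mathcal L/2\leq0$ on $X$ near $b$, which is excluded. Hence the Levi form vanishes almost everywhere on $Z'$, that is, $[V_1,V_2]=0$ almost everywhere on $Z'$. Two Lipschitz fields with this property have commuting local flows \cite{RS}. (If $Z$ is $\Cc^2$, this is the classical theorem.)

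For $s\in S$ write $e^{\tau V_1}\Gamma(x,s)=\Gamma(x+\tau,s(\tau))$. The function $s(\tau)$ is continuous with values in $S$. By commutation, it is locally constant wherever $s(\tau)\in\operatorname{int}S$. If it were not constant, its image would contain an open interval $J\subset S$, whereas it takes only countably many values in $J$. So it is constant. Thus $\Gamma(\cdot,s)$ has continuous partial derivatives $V_1$ and $V_2$. Its image is a $\Cc^1$ graph tangent to $H$, hence a holomorphic graph.
\endproof

\begin{corollary}\label{C:minimal}
A local maximum set in a $\Cc^{1,1}$ hypersurface $Z\subset\P^2$ contains a connected lamination without isolated plaques.
\end{corollary}

\proof
Choose a minimal non-empty compact union of leaves $X$. It is connected. The union of its non-isolated plaques is a compact union of leaves, so it is either $X$ or empty. In the second case $X$ is a smooth compact curve. Its normal bundle contains the real line subbundle $TZ|_X/TX$, so $X\cdot X=0$. There is no such curve in $\P^2$.
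\endproof

\section{Constructing a holomorphic foliation}

This section is devoted to the following result.

\begin{theorem}\label{T:ext}
Let $X$ be a connected lamination without isolated plaques in a $\Cc^{1,1}$ hypersurface $Z\subset\P^2$. Then there is a holomorphic foliation $\Fc$ of $\P^2$ with finitely many singular points, none of them in $X$, such that the leaves of $X$ are leaves of $\Fc$.
\end{theorem}

We will expand the slope of the leaves in powers of a normal coordinate. The convergence of the expansion is in the spirit of the formal principle for compact submanifolds with positive normal bundle \cite{Gr,Hi}. Here we must also prove that the expansion exists.

\medskip\noindent{\bf Moving frames.}
Write $\D_r=\{|z|<r\}$ and $\D=\D_1$. In this section $\partial=\partial/\partial z$ and $\dbar=\partial/\partial\bar z$. For each $a\in X$ choose a holomorphic map $\gamma=\gamma_a:\D_4\to\C^3$ of the form
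$$\gamma(z)=(1,x,y_s(x)),\qquad x=x(a)+cz,\qquad[\gamma(0)]=a.$$
We use finitely many boxes and a fixed small $c>0$, so that the image stays in a fixed compact part of the box. These maps are uniformly bounded, and $|\gamma\wedge\gamma'|$ is uniformly bounded below. The constants $C,c$ below are independent of $a$ and of the integer $m$. The constants $C_m,c_m$ may depend on $m$.

Let $e_0=\gamma$, and let $e_1$ be the component of $\gamma'$ orthogonal to $e_0$. Let $e_2$ be orthogonal to both, with $\det(e_0,e_1,e_2)=1$. Put
$$h_j=|e_j|^2,\quad\alpha_j=\partial\log h_j,\quad A=\det(\gamma,\gamma',\gamma''),\quad g=\frac{h_1}{h_0},\quad F=\overline A\,\frac{h_2}{h_1},\quad k=FA.$$
Then $g\geq c>0$ and $k\geq0$. Differentiating the orthogonality relations and the determinant gives
\begin{equation}\label{e:frame}
\begin{aligned}
\partial e_0&=\alpha_0e_0+e_1,&\quad\partial e_1&=\alpha_1e_1+Ae_2,&\quad\partial e_2&=\alpha_2e_2,\\
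\dbar e_0&=0,&\dbar e_1&=-ge_0,&\dbar e_2&=-Fe_1.
\end{aligned}
\end{equation}
Since $\partial$ and $\dbar$ commute, we get
\begin{equation}\label{e:struct}
\dbar\alpha_0=g,\qquad\dbar\alpha_1=k-g,\qquad\dbar\alpha_2=-k,\qquad\partial F=(\alpha_2-\alpha_1)F.
\end{equation}

Let $L_0,L_1,L_2$ be the successive quotients of the flag $0\subset\langle e_0\rangle\subset\langle e_0,e_1\rangle\subset\C^3$. They are Hermitian holomorphic line bundles on the leaves, with holomorphic frames induced by the $e_j$. The tangent bundle of a leaf is $T=L_1L_0^{-1}$ and its normal bundle is $N=L_2L_0^{-1}$. Define
$$E_m=L_2L_1^{-1}N^{-m}=T^{-1}N^{1-m},\qquad m\geq0.$$
Sections are represented by functions in these frames, but $|\cdot|$ always denotes their Hermitian norm. We write $\nabla$ for the Chern covariant derivative along $\partial/\partial z$. Thus $\nabla=\partial+\alpha_2-\alpha_0$ on $N$, and $\nabla=\partial+\alpha_2-\alpha_1$ on $E_0$. The frame of $E_m$ has squared norm $(h_2/h_1)(h_0/h_2)^m$, and by \eqref{e:struct}
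\begin{equation}\label{e:curv}
\ddbar\log\big[(h_2/h_1)(h_0/h_2)^m\big]=(m+1)g+(m-2)k.
\end{equation}
So $E_m$ is uniformly negative for $m\geq2$.

Fix a small $r>0$ and let $r_m=r/\sqrt{m+1}$ and $D_m=\D_{r_m}$. For a disc $D$, let $\|u\|_D$ be the $L^4$ norm for the {\it normalized} area measure of $D$. Let $\av_m$ denote the mean value over the circle $\partial D_m$.

\begin{lemma}\label{L:ell}
There are $\theta<1$, $\mu_0>0$ and $C$ such that every section $u$ of $E_m$ of class $W^{1,4}$ on $2D_m$ satisfies the following.
\begin{itemize}
\item[(a)] If $m\geq2$ and $0<\tau\leq1$, then
$$|u(0)|^\tau\leq\theta^\tau\av_m|u|^\tau+C\big(r_m\|\dbar u\|_{D_m}\big)^\tau.$$
\item[(b)] If $m\geq0$ and $\mu$ is a function with $|\mu|\leq\mu_0$, then
$$\|\nabla u\|_{D_m}\leq C\Big(\|\dbar u+\mu\nabla u\|_{2D_m}+r_m^{-1}\sup_{2D_m}|u|\Big).$$
\end{itemize}
\end{lemma}

\proof
Multiply the frame of $E_m$ by the exponential of a holomorphic polynomial of degree two, so that its norm becomes $e^\varphi$ with
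$$\varphi=\kappa|z|^2+O\big((m+1)|z|^3\big),\qquad|\kappa|\leq C(m+1).$$
On $2D_m$ we have $|\varphi|\leq C$ and $|\partial\varphi|\leq C/r_m$. Let $\hat u$ be the coefficient of $u$ in the new frame.

If $m\geq2$, then $\kappa\geq c(m+1)$ by \eqref{e:curv}. Since $r$ is small, $e^{-\varphi}\leq\theta<1$ on $\partial D_m$. On $D_m$ write $\hat u=u_0+u_1$, where $u_0$ is the Cauchy transform of $\dbar\hat u|_{D_m}$ and $u_1$ is holomorphic. H\"older's inequality gives $\sup|u_0|\leq Cr_m\|\dbar u\|_{D_m}$. Now (a) follows from the subharmonicity of $|u_1|^\tau$ and the subadditivity of $x\mapsto x^\tau$.

For (b), rescale $D_m$ to the unit disc. Apply the Calder\'on--Zygmund inequality $\|\partial v\|_{L^4}\leq C\|\dbar v\|_{L^4}$ to the product $v$ of $\hat u$ with a cutoff function. The term $\mu\,\partial v$ is absorbed if $\mu_0$ is small.
\endproof

\medskip\noindent{\bf The equation of the neighboring leaves.}
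For $\nu\in\C$ let
$$\Phi(z,\nu)=e_0(z)+\nu e_2(z).$$
The map $[\Phi]$ is a diffeomorphism from $\D_3$ times a small disc, of uniform size, onto an open subset of $\P^2$. If $\nu$ is regarded as a vector of $N$, the point $[\Phi]$ does not depend on the parametrization of the leaf. For a small $\epsilon>0$ let
$$Y=\big\{(a,\nu):\ a\in X,\ \nu\in N_a,\ 0<|\nu|\leq\epsilon,\ [\Phi(0,\nu)]\in X\big\},$$
where $\Phi$ is built from $\gamma_a$. Since no plaque is isolated, $Y$ contains arbitrarily small vectors over each $a\in X$.

Given a point of $Y$, the plaque through the corresponding point of $X$ is $\Cc^1$-close to the plaque of $a$ and disjoint from it. In the coordinates $(z,\nu)$ it is therefore the graph of a smooth non-vanishing section $\nu(z)$ of $N$ over $\D_3$. We call this section a {\it neighbor}. For a neighbor we put
$$\delta=|\nu(0)|,\qquad p=\nabla\nu,\qquad\Dc=\dbar+F\nu\nabla.$$
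The operator $\Dc$ acts on sections of all our line bundles and satisfies the Leibniz rule. By \eqref{e:frame}, the derivatives of $z\mapsto\Phi(z,\nu(z))$ are
\begin{equation}\label{e:dPhi}
\partial\Phi=\alpha_0\Phi+e_1+pe_2,\qquad\dbar\Phi=-F\nu e_1+(\dbar\nu)e_2.
\end{equation}
So the tangent line of the neighboring plaque corresponds to the plane $\langle\Phi,e_1+pe_2\rangle$. In other words $p$ is its slope. We regard $p$ as a function on $Y$ with values in $E_0$.

\begin{lemma}\label{L:eq}
If $\epsilon$ is small, every neighbor satisfies
\begin{equation}\label{e:main}
\Dc\nu=0,\qquad\Dc p+Fp^2+(g+k)\nu=0.
\end{equation}
Moreover, on $\D_3$ and with uniform constants,
\begin{equation}\label{e:harnack}
|p|\leq C|\nu|,\qquad\delta/C_0\leq|\nu|\leq C_0\delta,\qquad\|\nabla p\|_{D_0}\leq C\delta.
\end{equation}
\end{lemma}

\proof
The plaque is a complex curve, so $\dbar\Phi$ lies in the span of $\Phi$ and $\partial\Phi$. By \eqref{e:dPhi} this means $\dbar\nu=-F\nu p$, which is the first equation. Using \eqref{e:struct}, we then get
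$$\dbar p=(\partial+\alpha_2-\alpha_0)(-F\nu p)-(g+k)\nu=-F\nu\nabla p-Fp^2-(g+k)\nu,$$
which is the second.

The tangent line of a leaf is the complex tangent line of $Z$, so it is a Lipschitz function on $X$. This gives $|p|\leq C|\nu|$. Hence $\log|\nu|$ has bounded gradient, which gives the second estimate. The third follows from Lemma \ref{L:ell}(b) with $\mu=F\nu$, since $\Dc p=O(\delta)$.
\endproof

The next lemma is the last place where the hypersurface is used. It compares nearby leaves, as Barrett and Forn\ae ss do for Levi foliations \cite{BF}.

\begin{lemma}\label{L:first}
There is a bounded section $p_1$ of $E_1$ over $X$ such that $|p-p_1\nu|\leq C|\nu|^2$ on $Y$.
\end{lemma}

\proof
Let $\nu,\nu'$ be two neighbors over the same point $a$, with $|\nu'(0)|\leq|\nu(0)|=\delta$, and let $p,p'$ be their slopes. For a local $\Cc^{1,1}$ defining function $\rho$ of $Z$ we have
$$\rho([\Phi(z,\nu)])=\Re(b(z)\nu)+O(|\nu|^2).$$
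The function $|b|$ is bounded below, because $\ker\partial\rho$ is the tangent line of the leaf. So the arguments of $b\nu$ and $b\nu'$ are within $C\delta$ of $\pm\pi/2$. For a suitable sign, $f=\log(\pm\nu/\nu')$ has therefore a branch with $|\Im f|\leq C\delta$. Moreover
$$\dbar f=-F(p-p'),\qquad\partial f=p/\nu-p'/\nu'.$$
By \eqref{e:harnack} and Sobolev's embedding, $\dbar f$ has $\Cc^{1/2}$ norm $O(\delta)$ on $D_0$. So on $\frac12D_0$ we can write $f=f_0+f_1$, where $f_0$ has $\Cc^1$ norm $O(\delta)$ and $f_1$ is holomorphic with $\Im f_1=O(\delta)$. It follows that
$$|p/\nu-p'/\nu'|\leq C\delta\qquad\text{at }z=0.$$
Thus $p'/\nu'$ has a limit $p_1(a)$ when $\nu'(0)\to0$, and this limit satisfies the estimate.
\endproof

Substituting a formal series $p=\sum_{m\geq1}p_m\nu^m$ in \eqref{e:main} leads to the equations
\begin{equation}\label{e:rec}
\dbar p_m=R_m,\qquad R_1=-(g+k),\qquad R_m=-F\Big(\nabla p_{m-1}+\sum_{j=1}^{m-1}p_jp_{m-j}\Big)\quad(m\geq2).
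\end{equation}
They are intrinsic on the leaves. Indeed $(g+k)\,dz\otimes d\bar z$ is a $(0,1)$-form with values in $T^{-1}=E_1$, and $F\,d\bar z$ is a $(0,1)$-form with values in $L_1L_2^{-1}=TN^{-1}$. So $R_m\,d\bar z$ takes values in $E_m$ when the $p_j$ are sections of $E_j$.

\begin{lemma}\label{L:jets}
There are sections $p_m$ of $E_m$ over $X$, $m\geq1$, smooth along the leaves, which solve \eqref{e:rec}. Each $p_m$ and each of its leafwise derivatives is bounded on $X$, and
\begin{equation}\label{e:taylor}
\Big|p-\sum_{j=1}^mp_j\nu^j\Big|\leq C_m|\nu|^{m+1}\qquad\text{on }Y.
\end{equation}
\end{lemma}

\proof
Let $m\geq1$ and assume that $p_1,\dots,p_{m-1}$ have been constructed. Put
$$P=\sum_{j<m}p_j\nu^j,\qquad q=(p-P)/\nu^m.$$
Then $q$ is bounded on $Y$, by induction, or by \eqref{e:harnack} when $m=1$. In this proof the constants in $O(\cdot)$ depend on $m$. Since $\Dc\nu=0$, the equations \eqref{e:rec} of order less than $m$ give
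$$\Dc P+FP^2+(g+k)\nu=-R_m\nu^m+O(|\nu|^{m+1})$$
along any neighbor. Subtracting this from \eqref{e:main}, we obtain
$$\Dc q=R_m-F(p+P)q+O(\delta)=R_m+O(\delta).$$
Lemma \ref{L:ell}(b) now gives
\begin{equation}\label{e:q}
\|\nabla q\|_{D_m}\leq C_m,\qquad\text{and hence}\qquad\|\dbar q-R_m\|_{D_m}\leq C_m\delta.
\end{equation}

If $m=1$, then $q\to p_1$ uniformly as $\delta\to0$, by Lemma \ref{L:first}. So $\dbar p_1=R_1$, and elliptic regularity finishes this case. Assume from now on that $m\geq2$.

\smallskip
{\it Construction of $p_m$.} Fix a leaf and a point $a$ on it. Take a sequence of neighbors at $a$ with $\delta\to0$. A neighbor is determined by its value at one point. So by \eqref{e:harnack}, these neighbors continue to larger and larger simply connected domains, which exhaust the universal cover of the leaf. The corresponding sections $q$ are uniformly bounded, and locally bounded in $W^{1,4}$. By \eqref{e:q}, a subsequence converges to a bounded solution of $\dbar p_m=R_m$ on the universal cover.

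By Lemma \ref{L:ell}(a), a bounded holomorphic section $u$ of $E_m$ on this cover satisfies $\sup|u|\leq\theta\sup|u|$, so it is zero. The bounded solution is therefore unique, and it descends to the leaf. It is bounded by $\sup_Y|q|$, whatever the leaf. Elliptic regularity gives the bounds on its derivatives.

\smallskip
{\it The remainder.} Let $u=q-p_m$. It is bounded on $Y$, and $\|\dbar u\|_{D_m}\leq C_m\delta$ along neighbors. We have to show that $|u|\leq C_m|\nu|$.

By \eqref{e:struct} and \eqref{e:main},
$$\ddbar\log|\nu|^2=-(g+k)-2\Re(F\nabla p).$$
Let $\ell=\log(|\nu|/\delta)$. Green's formula and \eqref{e:harnack} give $\av_m\ell\leq-2c_m+C_m\delta$. Choose $\delta_m\leq\epsilon/C_0$ so that $\av_m\ell\leq-c_m$ for $\delta\leq\delta_m$. Since $|\ell|\leq\log C_0$, we then have $\av_me^{\tau\ell}\leq1-c_m\tau+C\tau^2$. So there is $\tau\in(0,1]$, depending only on $m$, such that
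$$\av_m|\nu|^\tau\leq\delta^\tau\qquad\text{whenever }\delta\leq\delta_m.$$

For $\kappa>0$ consider the finite number
$$M_\kappa=\sup_Y\frac{|u|^\tau}{|\nu|^\tau+\kappa}.$$
At a point of $Y$ with $\delta\geq\delta_m$, the quotient is at most $C_m$. If $\delta\leq\delta_m$, the neighbor stays in $Y$, and Lemma \ref{L:ell}(a) gives
$$|u(0)|^\tau\leq\theta^\tau M_\kappa(\delta^\tau+\kappa)+C_m\delta^\tau.$$
Hence $M_\kappa\leq\theta^\tau M_\kappa+C_m$. So $M_\kappa$ is bounded independently of $\kappa$. Letting $\kappa\to0$ gives \eqref{e:taylor}.
\endproof

\begin{lemma}\label{L:conv}
The series $P=\sum_{m\geq1}p_m\nu^m$ has a positive radius of convergence, uniformly on $X$. Moreover $p=P$ at all points of $Y$ with $|\nu|$ small enough.
\end{lemma}

\proof
Let $\|\cdot\|_m$ be the supremum of $\|\cdot\|_{D_m}$ over all the parametrizations $\gamma_a$. The image of $2D_m$ under one of them is covered by a bounded number of images of $D_m$. Lemma \ref{L:ell}(a), with $\tau=1$, gives
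$$(1-\theta)\sup_X|p_m|\leq Cr_m\|R_m\|_m,\qquad m\geq2.$$
Then Lemma \ref{L:ell}(b), with $\mu=0$, gives $\|\nabla p_m\|_m\leq C\|R_m\|_m$. So the numbers $b_m=\sup_X|p_m|+\|\nabla p_m\|_m$ satisfy
$$b_m\leq C\Big(b_{m-1}+\sum_{j=1}^{m-1}b_jb_{m-j}\Big),\qquad m\geq2,$$
with $C$ independent of $m$. They are dominated by the Taylor coefficients of the analytic solution $B(t)$ of $B=b_1t+C(tB+B^2)$, $B(0)=0$. Hence $b_m\leq C^m$.

For $|\nu|$ small, the series therefore converges uniformly, and its first derivatives converge in $L^4$ in the variable $z$. By \eqref{e:rec},
\begin{equation}\label{e:exact}
\sum_{m\geq1}(\dbar p_m+F\nu\nabla p_m)\nu^m+FP^2+(g+k)\nu=0.
\end{equation}
Decrease $\epsilon$ so that all this holds for $|\nu|\leq2C_0\epsilon$.

For $m\geq2$ let $u=(p-P)/\nu^m$, which takes values in $E_m$. It is bounded on $Y$ by \eqref{e:taylor}. By \eqref{e:main} and \eqref{e:exact}, $\Dc u=-F(p+P)u$ along neighbors, so $|\Dc u|\leq C\epsilon|u|$. Lemma \ref{L:ell}(b) gives
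$$r_m\|\nabla u\|_{D_m}\leq C\sup_{2D_m}|u|,\qquad\text{and hence}\qquad r_m\|\dbar u\|_{D_m}\leq C\epsilon\sup_{2D_m}|u|.$$
By Lemma \ref{L:ell}(a), $|u(0)|\leq(\theta+C\epsilon)\sup_{2D_m}|u|$. Fix $\epsilon$, independently of $m$, such that $\theta+C\epsilon<1$. A neighbor with $\delta\leq\epsilon/C_0$ stays in $Y$. So the supremum of $|u|$ on $Y$ equals its supremum on $Y\cap\{|\nu|\geq\epsilon/C_0\}$. This gives
$$|p-P|\leq C\,(C_0|\nu|/\epsilon)^m\qquad\text{on }Y.$$
Letting $m\to\infty$, we get $p=P$ for $|\nu|<\epsilon/C_0$.
\endproof

\proof[Proof of Theorem \ref{T:ext}]
Fix $a\in X$ and regard $(z,\nu)$ as independent variables. Let
$$W=\frac{\partial}{\partial\bar z}+F\nu\Big(\frac{\partial}{\partial z}-(\alpha_2-\alpha_0)\,\nu\frac{\partial}{\partial\nu}\Big).$$
By \eqref{e:frame}, $W\Phi=F\nu\alpha_0\Phi$ and $\partial\Phi/\partial\bar\nu=0$. So $W$ and $\partial/\partial\bar\nu$ span the $(0,1)$-vectors of $\P^2$ in these coordinates. Let $\Psi=e_1+P(z,\nu)e_2$. Then $\partial\Psi/\partial\bar\nu=0$. Modulo $\Phi$ and $\Psi$ we have $e_0\equiv-\nu e_2$ and $e_1\equiv-Pe_2$, so \eqref{e:frame} gives
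$$W\Psi\equiv\big(WP+F\nu(\alpha_2-\alpha_1)P+FP^2+(g+k)\nu\big)e_2.$$
The coefficient is the left side of \eqref{e:exact}, so it vanishes. Hence the plane $\langle\Phi,\Psi\rangle$, which is continuous and of class $W^{1,4}$, depends holomorphically on the point $[\Phi]$.

We have thus a holomorphic line field on a ball $B(a,3\epsilon')$, with $\epsilon'$ independent of $a$. By Lemma \ref{L:conv} it is tangent to the leaves at all points of $X$ in this ball. If $B(b,\epsilon')$ meets $B(a,\epsilon')$, it is contained in $B(a,3\epsilon')$. The fields attached to $a$ and $b$ agree there along infinitely many plaques accumulating at $b$, so they agree on $B(b,\epsilon')$. We obtain a holomorphic line field on the $\epsilon'$-neighborhood $V$ of $X$.

We conclude as in Lins Neto \cite{LN}. Since $X$ is locally a closed union of holomorphic graphs, its complement is locally pseudoconvex. So the components of $\P^2\setminus X$ are Stein \cite{Ta}. Each of them lies in $V$ outside a compact subset, and all but finitely many lie entirely in $V$. In generic affine coordinates, the slope $dy/dx$ of our line field is a meromorphic function on $V$. By the Hartogs theorem for meromorphic functions on Stein surfaces (see \cite{Iv}), it coincides near $X$ with a meromorphic function on $\P^2$. This rational slope defines $\Fc$.
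\endproof

\section{Foliations on K\"ahler surfaces}

Let $(M,\omega)$ be a compact connected K\"ahler surface. A holomorphic foliation $\Fc$ on $M$ is given by a holomorphic $1$-form $\sigma$ with isolated zeros and with values in a line bundle $N_\Fc$, its normal bundle.

\begin{theorem}\label{T:chern}
Suppose that there is a compact union of leaves $X$, with $\emptyset\neq X\neq M$, which contains no singular point of $\Fc$ and has no isolated plaque. Then $c_1(N_\Fc)^2\leq0$.
\end{theorem}

Let $U=M\setminus X$. Near a regular point we use a flow box $(z,t)\in\D\times\D$, in which $\sigma=dt\otimes\partial_t$ and $X=\D\times S$. A Hermitian metric on $N_\Fc|_U$ has local weights $\phi=\log|\partial_t|^2$. It defines smooth real $(1,1)$-forms on all of $U$, given in flow boxes by
$$\Theta=i\ddbar\phi,\qquad\eta=e^\phi\,i\,dt\wedge d\bar t,\qquad G=\Theta-\eta.$$
Indeed $-\Theta$ is the curvature form, and $\eta$ is $i\sigma\wedge\bar\sigma$ contracted with the metric.

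We will solve the vortex equation $G\wedge\omega=0$. It is of Kazdan--Warner type \cite{KW}, and it is the Hermite--Einstein equation of the Higgs field $\sigma$. Its use to bound a Chern number follows Simpson \cite{Sim}. The point here is to impose that $\eta$ behave near $X$ like the Poincar\'e metric of $\D\setminus S$, and to show that $X$ then contributes nothing.

In a flow box, let $e^{\psi(t)}|dt|^2$ be the complete Poincar\'e metric on the components of $\D\setminus S$, normalized by $\psi_{t\bar t}=e^\psi$. For the weight $\psi$ we have $G=0$.

\begin{lemma}\label{L:poinc}
Let $D'\subset\D$ be a neighborhood of $t_0\in S$, and let $\psi'$ be the weight of the Poincar\'e metric of $D'\setminus S$. When $t\to t_0$ in $\D\setminus S$,
$$\psi\to+\infty,\qquad\psi'-\psi\to0,\qquad\partial_t(\psi'-\psi)=o(e^{\psi/2}).$$
If $S$ has area zero, then $e^\psi$ is not integrable on $D'$.
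\end{lemma}

\proof
Let $\pi_t$ be a universal covering map from $\D$ to a component of $\D\setminus S$, with $\pi_t(0)=t$. It omits $t_0$. So by the theorems of Montel and Hurwitz, $\pi_t\to t_0$ locally uniformly. In particular $e^{\psi(t)}=2|\pi_t'(0)|^{-2}\to\infty$, and $\pi_t(\D_R)\subset D'\setminus S$ for radii $R\to1$. By the Schwarz lemma, $v=(\psi'-\psi)\circ\pi_t$ tends to $0$ locally uniformly. So does $v_{\zeta\bar\zeta}=2(e^v-1)(1-|\zeta|^2)^{-2}$. Hence $dv(0)\to0$, which gives the third assertion.

Suppose that $S$ has area zero. Let $\chi$ be a cutoff function in $D'$, equal to $1$ near $t_0$. Since $t_0$ is not isolated, we can choose any number $n$ of points $t_j\in S$ where $\chi=1$. The Poincar\'e weight $\psi_n$ of $\D\setminus\{t_1,\dots,t_n\}$ satisfies
$$0\leq\psi_n\leq\psi,\qquad(\psi_n)_{t\bar t}=e^{\psi_n}-\pi\sum_j\delta_{t_j}.$$
Testing against $\chi$ gives $\pi n\leq C\int_{D'}e^\psi$, with $C$ independent of $n$.
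\endproof

In the rest of this section $\nabla$ is the Euclidean gradient in a flow box. We say that a function $v$ on $\D\times(\D\setminus S)$ has {\it finite energy} if
$$\int_{K\setminus X}\big(|\nabla v|^2+e^\psi|v|^2\big)<\infty\qquad\text{for every compact }K\subset\D\times\D.$$

\begin{proposition}\label{P:vortex}
There is a smooth metric on $N_\Fc|_U$ with $G\wedge\omega=0$ and with the following properties. In each flow box, $\phi-\psi$ is bounded on $K\setminus X$ for every compact $K$, and $\partial\phi/\partial z$ has finite energy.
\end{proposition}

\proof
{\it An approximate solution.} Cover $X$ by finitely many flow boxes, and take functions $\chi_j$ supported in them with $\sum\chi_j=1$ near $X$. Let $\psi_j$ be the weights of the corresponding Poincar\'e metrics on $N_\Fc$. Choose a smooth metric on $N_\Fc|_U$ with weight $\phi_*=\sum\chi_j\psi_j$ near $X$, and let $\eta_*,G_*$ be its forms.

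In a flow box, $\phi_*=\psi+\sum\chi_ju_j$ near $X$, where $u_j=\psi_j-\psi$ depends locally only on $t$. Apply Lemma \ref{L:poinc} on a small transversal common to two boxes. As we approach $X$ in the support of $\chi_j$, we get
$$u_j\to0,\qquad du_j=o(e^{\psi/2}),\qquad(u_j)_{t\bar t}=(e^{u_j}-1)e^\psi=o(e^\psi).$$
Hence $\phi_*-\psi\to0$ and $G_*=o(e^\psi)$.

\smallskip
{\it Existence.} For $\phi=\phi_*+u$ the equation becomes
\begin{equation}\label{e:KW}
\Delta u=(e^u-1)a+b,\qquad\text{where }\ \Delta u=\frac{i\ddbar u\wedge\omega}{\omega^2},\ \ a=\frac{\eta_*\wedge\omega}{\omega^2}\geq0,\ \ b=-\frac{G_*\wedge\omega}{\omega^2}.
\end{equation}
Near $X$ the function $a$ is comparable to $e^\psi$, and $b=o(a)$. So $b-a/2$ extends continuously to $M$ with the value $-\infty$ on $X$. Its integral over $M$ is $-\infty$. This is clear if $X$ has positive measure, and follows from Lemma \ref{L:poinc} otherwise. Hence there is a smooth function $f_-\geq b-a/2$ on $M$ with mean zero. In the same way there is a smooth $f_+\leq b+a$ with mean zero.

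Solve $\Delta v_\pm=f_\pm$ on $M$, and add constants so that $v_-\leq-\log2$ and $v_+\geq\log2$. Then $v_-$ is a subsolution of \eqref{e:KW} and $v_+$ is a supersolution. Exhaust $U$ by smoothly bounded open sets $U_n\Subset U$. By the method of sub- and supersolutions, \eqref{e:KW} has a solution $u_n$ on $U_n$ with zero boundary values and $v_-\leq u_n\leq v_+$. By interior elliptic estimates, a subsequence converges in $\Cc^\infty_{\rm loc}(U)$ to a bounded solution $u$. We take $\phi=\phi_*+u$.

\smallskip
{\it The function $v=\phi-\psi$ has finite energy.} In a flow box,
$$i\ddbar v\wedge\omega=(e^v-1)e^\psi\,i\,dt\wedge d\bar t\wedge\omega.$$
Since $\omega$ is closed, this equation has the form
\begin{equation}\label{e:div}
\operatorname{div}(\mathcal A\nabla v)=\lambda e^{\psi(t)}(e^v-1).
\end{equation}
Here the positive definite matrix $\mathcal A$ and the function $\lambda>0$ are smooth on the whole box.

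The functions $v_n=u_n+\phi_*-\psi$ solve \eqref{e:div} on $U_n$. Let $\chi$ be a cutoff function in the box and let $\kappa>0$. On the support of $\chi$ the $v_n$ are uniformly bounded, and $|v_n|<\kappa$ on $\partial U_n$ for large $n$. So we can test the equation against $\chi^2\tilde v_n$, where $\tilde v_n=\operatorname{sign}(v_n)(|v_n|-\kappa)_+$. Since $(e^{v_n}-1)\tilde v_n\geq c\,\tilde v_n^2$, we get
$$\int_{U_n}\chi^2\big(|\nabla\tilde v_n|^2+e^\psi\tilde v_n^2\big)\leq C\int_{U_n}|\nabla\chi|^2\tilde v_n^2\leq C.$$
The constant is independent of $n$ and $\kappa$. Let $n\to\infty$ and then $\kappa\to0$. By Fatou's lemma, $v$ has finite energy.

\smallskip
{\it Cutoff functions.} The Hermitian metric $\omega+\eta$ is complete on $U$. Indeed, a divergent path of finite $\omega$-length converges to a point of $X$, and then it has infinite $\eta$-length. So there are smooth functions $0\leq\xi_n\leq1$ with compact support in $U$, equal to $1$ on any given compact set for large $n$, with $|d\xi_n|\leq1$ in this metric. On compact parts of a flow box,
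\begin{equation}\label{e:cut}
|\nabla\xi_n|\leq Ce^{\psi/2}.
\end{equation}
If $f$ has finite energy and vanishes outside a compact part of the box, then $\xi_nf\to f$ in the energy norm. Every such $f$ is therefore an admissible test function for \eqref{e:div}.

\smallskip
{\it The derivative along the leaves.} For a small $h\in\C$, write $f^h(z,t)=f(z+h,t)$ and $D_hf=(f^h-f)/|h|$. Let $w=D_hv$. The set $X$ and the function $\psi$ are invariant under this translation, so
$$\operatorname{div}\big(\mathcal A^h\nabla w+(D_h\mathcal A)\nabla v\big)=e^\psi\big(\lambda^hD_h(e^v)+(D_h\lambda)(e^v-1)\big).$$
Since $v$ is bounded, $wD_h(e^v)\geq cw^2$ and $|e^v-1|\leq C|v|$. Testing against $\chi^2w$ gives
$$\int\chi^2\big(|\nabla w|^2+e^\psi w^2\big)\leq C\int_{\operatorname{supp}\chi\setminus X}\big(w^2+|\nabla v|^2+e^\psi v^2\big).$$
The right side is bounded independently of $h$, because $v$ has finite energy. Let $h\to0$ along the real and imaginary axes. We find that $\partial v/\partial z=\partial\phi/\partial z$ has finite energy.
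\endproof

\proof[Proof of Theorem \ref{T:chern}]
We use the metric of Proposition \ref{P:vortex}, and write $w=\partial\phi/\partial z$ in flow boxes. Three of the four coefficients of $G$ are $\phi_{z\bar z}$, $\phi_{z\bar t}$ and $\phi_{t\bar z}$. They are derivatives of $w$ or $\overline w$. The equation $G\wedge\omega=0$ expresses the fourth in terms of these. So on compact parts of a box,
\begin{equation}\label{e:G}
|G|\leq C|\nabla w|.
\end{equation}

We first localize $c_1(N_\Fc)^2$ in $U$, by the argument of Baum and Bott \cite{BB}. A change of flow box adds a multiple of $dt$ to $\partial\phi$. So the component of $\partial\phi$ orthogonal to $dt$ is well defined on the regular part of $U$. Multiply it by a cutoff function on $M$ which is $1$ near $X$ and $0$ near the singular points. We get a smooth $(1,0)$-form $\beta$ on $U$. Near $X$, it is the product of $w$ with a form which is smooth across $X$, and $\partial\phi-\beta$ is a multiple of $dt$. Put
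$$\Theta'=\Theta+i\dbar\beta=-i\dbar(\partial\phi-\beta).$$
The same construction, applied to a smooth metric on $N_\Fc$ over all of $M$, gives a form $\Theta_0'$ on $M$. By Stokes' formula, $\int_M\Theta_0'^{\,2}=4\pi^2c_1(N_\Fc)^2$.

On $U$ we have $\Theta'-\Theta_0'=\dbar\alpha$, where $\alpha=-i\big(\partial(\phi-\phi_0)-\beta+\beta_0\big)$ is a global $(1,0)$-form. Near $X$, the forms $\Theta'$, $\Theta_0'$ and $\alpha$ are all divisible by $dt$. Hence $\Theta'^{\,2}$, $\Theta_0'^{\,2}$ and $\alpha\wedge(\Theta'+\Theta_0')$ have compact support in $U$. By Stokes' formula again,
\begin{equation}\label{e:BB}
\int_U\Theta'^{\,2}=4\pi^2c_1(N_\Fc)^2.
\end{equation}

Next let $Q=i\ddbar\eta-\Theta\wedge\eta$. In a flow box, $Q=i\partial\phi\wedge\dbar\phi\wedge\eta\geq0$. By continuity $Q\geq0$ on all of $U$. This positivity is the one used by Demailly \cite{De2} and Touzet \cite{To}. Since $\eta^2=0$,
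$$\Theta^2=G^2+2\Theta\wedge\eta=G^2-2Q-2i\dbar\partial\eta.$$
Therefore
\begin{equation}\label{e:identity}
\Theta'^{\,2}=G^2-2Q+i\dbar\,\Xi,\qquad\text{where}\quad\Xi=\beta\wedge(2\Theta+i\dbar\beta)-2\partial\eta.
\end{equation}
Near $X$ we have $\partial\eta=\partial\phi\wedge\eta=\beta\wedge\eta$. So the terms of size $e^\psi|w|$ in $\Xi$ cancel, and
$$\Xi=\beta\wedge(2G+i\dbar\beta)\qquad\text{near }X.$$
By \eqref{e:cut} and \eqref{e:G},
$$|\dbar\xi_n\wedge\Xi|\leq Ce^{\psi/2}|w|\big(|w|+|\nabla w|\big)\leq C\big(e^\psi|w|^2+|\nabla w|^2\big).$$
The right side is integrable near $X$, by Proposition \ref{P:vortex}. By dominated convergence, $\int\xi_n\,\dbar\,\Xi=-\int\dbar\xi_n\wedge\Xi$ tends to $0$. From \eqref{e:BB} and \eqref{e:identity} we obtain
$$4\pi^2c_1(N_\Fc)^2=\lim_{n\to\infty}\int_U\xi_n\,(G^2-2Q).$$
The real $(1,1)$-form $G$ has trace zero, so $G^2\leq0$ pointwise. Since $Q\geq0$, the theorem follows.
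\endproof

\begin{remark}\label{R:degree}
On $\P^2$ we have $N_\Fc=\mathcal O(l)$ with $l\geq2$, because $\Omega^1(l)$ has no non-zero section for $l\leq1$. So no set $X$ as in Theorem \ref{T:chern} exists. This applies in particular to the exceptional minimal sets of Camacho, Lins Neto and Sad \cite{CLS}, which were recently excluded for the Jouanolou foliations in \cite{CR}.
\end{remark}

\section{Strictly psh functions near $Z$ and near $\overline U$}

\proof[Proof of Theorem \ref{T:main}]
Suppose that there is no strictly psh function near $K$. By Proposition \ref{P:HB} and Corollary \ref{C:minimal}, $K$ contains a connected lamination $X$ without isolated plaques. By Theorem \ref{T:ext}, $X$ is a union of leaves of a holomorphic foliation $\Fc$ of $\P^2$ and contains no singular point. Theorem \ref{T:chern} gives $c_1(N_\Fc)^2\leq0$. But $c_1(N_\Fc)^2\geq4$ by Remark \ref{R:degree}. The formulation with currents follows from the duality recalled in Proposition \ref{P:HB}.
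\endproof

\proof[Proof of Theorem \ref{T:closure}]
Otherwise $\overline U$ contains a local maximum set $X$. Since $U$ is Stein, $X$ meets $\partial U$. By Theorem \ref{T:main} there is a strictly psh function $u$ near $\partial U$. Let $a$ be a point where $u$ is maximal on $X\cap\partial U$, and let $B\Subset B'$ be small coordinate balls centered at $a$. After subtracting a constant and a small multiple of $|z-a|^2$, we have $u(a)=0$ and $u<0$ on $X\cap\partial U\cap\partial B$.

The set $U\cap B'$ is a bounded pseudoconvex domain with Lipschitz boundary. By Demailly's theorem \cite{De1}, it carries a continuous negative psh function $\varrho$ which tends to $0$ at the boundary. For $L$ large, $u+L\varrho$ is negative on $X\cap\partial B$, and it vanishes at $a$.

Translate $\varrho$ slightly along the normal direction at $a$ and regularize it by convolution. This approximates $\varrho$, uniformly on $\overline U\cap\overline B$, by smooth psh functions defined near that set. We get a smooth strictly psh function near $X\cap\overline B$ whose maximum on this set is reached in $B$. This contradicts the choice of $X$.
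\endproof

By slicing we obtain a statement in all dimensions.

\begin{corollary}\label{C:slice}
Let $Z$ be a $\Cc^{1,1}$ real hypersurface in $\P^n$, $n\geq2$. No non-empty compact set $X\subset Z$ is a union of germs of smooth complex hypersurfaces.
\end{corollary}

\proof
For $n=2$, a strictly psh function near $X$ would reach its maximum on $X$ at a point of a complex curve contained in $X$, which is impossible.

Let $n\geq3$. The projective planes tangent to $Z$ form the image, under a locally Lipschitz map, of a manifold of real dimension $(2n-1)+4(n-3)=6n-13$. The space of all planes has real dimension $6n-12$. So almost every plane is transverse to $Z$. The planes meeting a given germ of complex hypersurface contain a non-empty open set. We can thus apply the case $n=2$ in a transverse plane which meets $X$.
\endproof

\begin{remark}
(1) Corollary \ref{C:slice} contains the case $X=Z$ of a compact Levi-flat hypersurface. More generally, the non-open CR orbits of a compact $\Cc^2$ hypersurface are immersed complex hypersurfaces, and their union is compact \cite{Jo}. So every compact connected $\Cc^2$ hypersurface of $\P^n$, $n\geq2$, consists of a single CR orbit. This is the global minimality which is assumed in \cite{DM}.

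(2) Theorem \ref{T:main} itself fails in $\P^3$. The smooth hypersurface $|z_0|^2+|z_1|^2=|z_2|^2+|z_3|^2$ contains a projective line. It also fails for the singular hypersurface $|z_0|=|z_1|$ of $\P^2$.
\end{remark}

\section{The $\dbar$-equation on the two sides of a pseudoconvex boundary}

\proof[Proof of Corollary \ref{C:dbar}]
(i) This follows from Theorem \ref{T:closure} and Kohn's theorem.

\smallskip
(ii) We use the usual duality between the two sides, see \cite{Sh}. Let $U^+=\P^2\setminus\overline U$. Let $u\in L^2_{p,0}(U^+)$ with $\dbar u\in L^2(U^+)$. If $p=0$, assume also that $u$ has mean zero. Let $f$ be the $(2-p,2)$-form $*\bar u$, extended by zero to $\P^2$. Its Dolbeault class vanishes. So $f=\dbar\alpha$ with $\|\alpha\|_{W^1(\P^2)}\leq C\|u\|_{L^2}$.

The form $\alpha$ is $\dbar$-closed on $U$. By (i), $\alpha=\dbar\beta$ on $U$ with $\|\beta\|_{W^1(U)}\leq C\|u\|_{L^2}$. Extend $\beta$ to $\P^2$ with a comparable $W^1$ norm. Then $\alpha'=\alpha-\dbar\beta$ vanishes on $U$, and it satisfies $\dbar\alpha'=f$ and $\|\alpha'\|_{L^2}\leq C\|u\|_{L^2}$. By Friedrichs' lemma, forms smooth on $\P^2$ are dense for the graph norm of $\dbar$ on $U^+$. So we can integrate by parts:
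$$\|u\|_{L^2}^2=\Big|\int u\wedge\dbar\alpha'\Big|=\Big|\int_{U^+}\dbar u\wedge\alpha'\Big|\leq C\|\dbar u\|_{L^2}\|u\|_{L^2}.$$
Thus $\|u\|_{L^2}\leq C\|\dbar u\|_{L^2}$, and the range of $\dbar$ in $L^2_{p,1}(U^+)$ is closed.

In bidegree $(p,2)$ the operator is onto. Indeed, an $L^2$ form of this bidegree on $U^+$ has an $L^2$ extension to $\P^2$ with vanishing Dolbeault class.

\smallskip
(iii) Let $v$ be a holomorphic vector field on $\P^2$ with isolated zeros. The contraction $\iota_v$ anticommutes with $\dbar$. Off the zeros of $v$, choose a smooth $(1,0)$-form $\vartheta$ with $\iota_v\vartheta=1$. Let $f$ be any smooth function on $\P^2$ which is holomorphic near these zeros. Then $\alpha=\vartheta\wedge\dbar f$ is smooth, and
$$\iota_v\alpha=\dbar f,\qquad\iota_v(\vartheta\wedge\dbar\alpha)=\dbar\alpha.$$
By (i) there is a $(2,1)$-form $\gamma$, smooth on $\overline U$, with $\dbar\gamma=\vartheta\wedge\dbar\alpha$. The form $\alpha+\iota_v\gamma$ is then $\dbar$-closed. So it equals $\dbar\beta$ for a $(1,0)$-form $\beta$ smooth on $\overline U$. The function
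$$\tilde f=f+\iota_v\beta$$
is smooth on $\overline U$ and holomorphic on $U$. It agrees with $f$ at the zeros of $v$ in $\overline U$.

Any two points of $\overline U$ are zeros of some such $v$, so the functions $\tilde f$ separate points. Given $a\in\overline U$ and a non-zero tangent vector at $a$, choose affine coordinates in which $a=0$ and the vector is $\partial_x$. Take $v=x^2\partial_x+(x+1)y\,\partial_y$, and $f=x$ near $0$. Since $v$ vanishes to second order along the $x$-axis, $\partial_x\tilde f(0)=1$. By compactness, finitely many functions $\tilde f$ embed $\overline U$.
\endproof

The Lipschitz continuity of the tangent plane was used in Proposition \ref{P:lam} and in Lemmas \ref{L:eq} and \ref{L:first}. Our method does not reach the following case.

\begin{question}
Is there a strictly psh function near every compact real hypersurface of class $\Cc^1$ in $\P^2$?
\end{question}

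\end{document}
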